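# The complexity of classifying countably categorical theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bi-interpretability of ℵ₀-categorical structures is Borel bireducible with the universal countable Borel equivalence relation $E_\infty$. The same then holds for topological isomorphism of oligomorphic groups, and for equivalence of the corresponding atomic toposes. It was not known whether these relations are non-smooth. The lower bound holds already for stable graphs. We also show that the outer automorphism groups of oligomorphic groups are exactly the totally disconnected locally compact Polish groups. For structures in a finite language they are exactly the countable groups. This answers questions of Nies–Schlicht–Tent, Nies–Paolini and Nies.

## 1. Introduction

An *oligomorphic group* is the automorphism group of a countably infinite ℵ₀-categorical structure $N$, with the topology of pointwise convergence. Group isomorphisms are topological unless we say otherwise.

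The classifying topos of the Morleyised theory of $N$ is the atomic topos of continuous $\operatorname{Aut}(N)$-sets [BS]. Caramello [C] proved that every complete geometric theory with an atomic classifying topos is countably categorical, and extended this representation to those that have a countable model. Categoricity recovers the group from the topos: it is the automorphism group of the unique point that is countable on atoms. By this and [AZ], the following are equivalent for two ℵ₀-categorical structures:

- their classifying toposes are equivalent (Morita equivalence);
- their automorphism groups are isomorphic;
- they are bi-interpretable.

We determine the complexity of this equivalence relation.

### Previous results

An equivalence relation $E$ on a standard Borel space is *Borel reducible* to $F$ if some Borel map $\Phi$ satisfies $xEy\iff\Phi(x)F\Phi(y)$. It is *smooth* if it is Borel reducible to equality of reals. Let $E_\infty$ be the orbit relation of the free group $F_2$ acting on its subsets by left translation. Every Borel equivalence relation with countable classes is Borel reducible to $E_\infty$ [DJK].

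Kechris, Nies and Tent [KNT], and Rosendal and Zielinski [RZ], showed that oligomorphic groups are classifiable by countable structures. Nies, Schlicht and Tent [NST] lowered the upper bound to $E_\infty$. They asked whether there is any lower bound above equality of reals, and suggested that there might be none for finite languages.

Subsequent results established smoothness in special cases. Paolini [P] proved it under weak elimination of imaginaries. Nies and Paolini [NP] proved it for groups with no algebraicity and for groups with finitely many essential subgroups up to conjugacy. They suggested that non-smoothness would require groups that are not *G-finite*. Here G-finite means that every open subgroup has a least open subgroup of finite index. For arbitrary closed subgroups of $\operatorname{Sym}(\mathbb N)$, isomorphism was recently shown to be universal analytic [D+], but the groups used there are not oligomorphic.

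For oligomorphic $G$, Nies and Paolini [NP] also proved that $\operatorname{Out}(G)=\operatorname{Aut}(G)/\operatorname{Inn}(G)$ is a totally disconnected locally compact (t.d.l.c.) Polish group. Here $\operatorname{Aut}(G)$ has the Polish topology of pointwise convergence on the cosets of open subgroups. They asked whether $\operatorname{Out}(G)$ is always profinite. For structures in a finite language it is countable, and Nies [N, Problem 2.1] asked whether it is finite.

### Results

**Theorem A.** *Bi-interpretability of ℵ₀-categorical structures, equivalently isomorphism of oligomorphic groups, is Borel bireducible with $E_\infty$. The lower bound is attained on stable ℵ₀-categorical graphs with G-finite automorphism groups.*

Stability cannot be strengthened to superstability. Superstable ℵ₀-categorical structures are ω-stable [L], and there are only countably many of these up to bi-interpretability [H2].

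**Theorem B.**

1. *The groups $\operatorname{Out}(G)$, for $G$ oligomorphic, are exactly the t.d.l.c. Polish groups. Each is realised by a stable structure.*
2. *The groups $\operatorname{Out}(\operatorname{Aut}N)$, for $N$ ℵ₀-categorical in a finite language, are exactly the countable groups. Each is realised by a stable graph.*

The construction also bears on reconstruction from the abstract automorphism group. For ω-stable ℵ₀-categorical structures, the automorphism group has the *small index property*: every subgroup of index less than $2^{\aleph_0}$ is open [HHLS]. Evans and Hewitt [EH] showed by unstable examples that in general the abstract group does not determine the structure up to bi-interpretability. See [BEKP] for finite languages. Write $\Lambda^\circ$ for the intersection of the open subgroups of finite index in $\Lambda$.

**Theorem C.** *Every metrizable profinite group is $\operatorname{Aut}(N)/\operatorname{Aut}(N)^\circ$ for a stable ℵ₀-categorical graph $N$. In particular, such graphs can fail the small index property. There are two stable ℵ₀-categorical structures in finite languages that have abstractly isomorphic automorphism groups but are not bi-interpretable.*

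All three theorems come from one construction. Throughout, $\Gamma$ and $\Delta$ are nonempty, connected, locally finite graphs.

**Theorem D.** *To each $\Gamma$ one can associate a countable graph $M_\Gamma$, partitioned into infinite classes $M^v$ $(v\in\Gamma)$, with the following properties. Let $G_\Gamma$ be the group of automorphisms of $M_\Gamma$ that preserve each class.*

1. *For each $v$, restriction identifies $G_\Gamma$ with the automorphism group of a stable ℵ₀-categorical structure on $M^v$.*
2. *$G_\Gamma$ is G-finite and has no proper open subgroup of finite index.*
3. *$G_\Gamma\cong G_\Delta$ if and only if $\Gamma\cong\Delta$. Moreover $\operatorname{Out}(G_\Gamma)\cong\operatorname{Aut}(\Gamma)$.*
4. *The induced graph on $M^v$ is stable and ℵ₀-categorical. Its automorphism group contains $G_\Gamma$ as a closed normal subgroup, and the quotient is the stabiliser $\operatorname{Aut}(\Gamma)_v$.*

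### Method

We use one sort for each vertex of $\Gamma$. Every element is definable from two elements of any neighbouring sort, so each sort interprets all the others. However, a tuple of bounded length reaches only boundedly far in $\Gamma$, so each sort is ℵ₀-categorical. The group remembers $\Gamma$ but not the choice of home sort.

The bound on closures comes from Hrushovski's stable pseudoplane [H1]; see [W] and [BBHS] for accounts. Section 2 is his machinery, and Section 5 adapts the usual dimension argument for stability. Recovering points from their stabilisers is a familiar consequence of weak elimination of imaginaries; compare [P].

Witnessing infinitely many relations by finite configurations is also an idea of Hrushovski (see [BEKP]), but his encoding destroys stability. We use expander graphs as witnesses, which preserves it.

## 2. Sparse graphs

Graphs are simple, and subsets carry the induced graph. Write $\partial Y$ for the set of edges leaving $Y$. We use the following standard fact; for example, take the cubic Ramanujan graphs of [M].

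**Fact.** *There is $h>0$ for which there are finite connected 3-regular graphs $X$ of arbitrarily large girth such that $|\partial Y|\ge h|Y|$ whenever $Y\subseteq X$ and $|Y|\le|X|/2$.*

Fix $h$, and call these graphs *expanders*. For $\alpha\in(1/2,2/3)$ and $n\geq 1$ put
$$\mu(n)=\min\{(p-\alpha q)/p:\ p,q\in\mathbb N,\ 1\le p\le n,\ p>\alpha q\}.$$
This sequence is positive and non-increasing, and $\mu(1)=1-\alpha$.

**Lemma 2.1.** *For comeagre many $\alpha$, $\sum_n\mu(n)=\infty$.*

*Proof.* Let $a/b\in(1/2,2/3)$ be rational, and suppose $a/b<\alpha<a/b+1/(4bm)$. If $p\le m$ and $p>\alpha q$, then $q<2m$ and $p-qa/b\ge1/b$. Hence $p-\alpha q\ge1/(2b)$. So $\mu(n)\ge1/(2bn)$ for all $n\le m$. Taking $m$ large, we see that for each $K$ the condition $\sum\mu(n)>K$ holds on an interval immediately to the right of every rational. It therefore holds on a dense open set. ∎

Fix an irrational $\alpha$ as in the lemma, so close to $2/3$ that
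$$\varepsilon:=1-3\alpha/2<h/4.$$
Put $\eta=\varepsilon/2$, so that $0<\eta<1-\alpha$. Define
$$f(0)=0,\quad f(1)=1,\quad f(2)=2-\alpha,\quad f(n+1)=f(n)+\min(\mu(n),\eta)\quad(n\ge2).$$
Then $f$ is strictly increasing and unbounded. For $n\ge1$,
$$f(n+1)-f(n)\le\mu(n),\qquad f(n)\le1+(1-\alpha)(n-1),\qquad f(n)\le2+\eta n.\tag{1}$$
Let $\beta(n)=\max\{m:f(m)\le n\}$.

For a finite graph $X$ with $e(X)$ edges put
$$\delta(X)=|X|-\alpha e(X),\qquad\delta(Y/X)=\delta(X\cup Y)-\delta(X).$$
Counting edges gives *submodularity*: $\delta(Y/X)\le\delta(Y/X\cap Y)$. Since $\alpha$ is irrational, $X\subsetneq Y$ implies $\delta(X)\ne\delta(Y)$.

A graph is *sparse* if $\delta(X)\ge f(|X|)$ for all its finite subsets $X$. By (1), forests are sparse.

A finite set $A\subseteq M$ is *closed*, written $A\le M$, if $\delta(Y/A)\ge0$ for all finite $Y\subseteq M$. Closed sets of vertices are always finite in this paper. By submodularity, $A\le M$ implies $A\cap X\le X$ for every $X\subseteq M$. It follows that $\le$ is transitive and that intersections of closed sets are closed.

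Let $M$ be sparse and let $X\subseteq M$ be finite. A finite superset $Z$ of $X$ with $\delta(Z)\le\delta(X)$ has at most $\beta(|X|)$ elements. So $\delta$ attains a minimum $d(X)$ on the finite supersets of $X$. Any minimiser $Z$ is closed. If $X\subseteq A\le M$, then $\delta(A\cap Z)\le\delta(Z)$, which forces $Z\subseteq A$.

Thus the minimiser is unique and is the least closed superset of $X$. We denote it by $\operatorname{cl}(X)$. It can be computed inside any closed superset of $X$. We record three properties.

- **(C1)** $|\operatorname{cl}(X)|\le\beta(|X|)$, and every connected component of $\operatorname{cl}(X)$ meets $X$. Indeed, deleting a component lowers $\delta$.
- **(C2)** The empty set, single vertices and edges are closed, since $f$ is increasing and agrees with $\delta$ on them.
- **(C3)** A vertex with two neighbours in a closed set belongs to that set, since $1-2\alpha<0$.

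A graph $D=B_1\cup B_2$ is the *free amalgam* of $B_1$ and $B_2$ over $A=B_1\cap B_2$ if no edge joins $B_1\setminus A$ to $B_2\setminus A$.

**Lemma 2.2.** *If $B_1,B_2$ are finite and sparse and $A$ is closed in both, then their free amalgam $D$ is sparse, and $B_1,B_2\le D$.*

*Proof.* For $Y\subseteq B_2\setminus A$ we have $\delta(Y/B_1)=\delta(Y/A)\ge0$. So $B_1\le D$, and likewise $B_2\le D$.

Every subset of $D$ is a free amalgam of the same kind, so it suffices to prove $\delta(D)\ge f(|D|)$. By symmetry we may assume $1\le p:=|B_2\setminus A|\le n:=|B_1|$. The number $\delta(B_2/A)$ is positive and of the form $p-\alpha q$. Hence, by (1),
$$\delta(D)=\delta(B_1)+\delta(B_2/A)\ge f(n)+p\mu(n)\ge f(n+p).\qquad∎$$

## 3. Markers

We now construct graphs that can be attached to any tuple, but cannot be created by free amalgamation over a closed set.

Given $k\ge1$, let $s=2+3+\dots+(k+1)$, and choose an integer
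$$L>\max\{3s/h,\ (s+2)/\eta\}.$$
Take an expander $X$ of girth at least $sL$. A shortest cycle of $X$ is isometrically embedded, so it contains a set $I$ of $s$ vertices at pairwise distance at least $L$. Partition $I$ into sets $I_1,\dots,I_k$ with $|I_l|=l+1$. Add new vertices $t_1,\dots,t_k$, and join $t_l$ to the vertices of $I_l$.

The resulting graph $W=X\cup\bar t$ is a *$k$-marker* with *core* $X$. For each $k$ there are $k$-markers with arbitrarily large cores. A *copy* of a graph means its image under an injective edge-preserving map; it need not be induced.

**Lemma 3.1.** *The graph $X\setminus I$ is connected.*

*Proof.* Otherwise it has a component $Y$ with $|Y|\le|X|/2$. All edges in $\partial Y$ end in $I$, so $|Y|\le3s/h<L$. Hence $Y$ is a tree. Some vertex of $Y$ then has at most one neighbour in $Y$, and so has two neighbours in $I$. This contradicts $L>2$. ∎

**Lemma 3.2.** *Suppose that a graph $D$ contains a copy of $W$, and that $A\le D$ contains at least half of the vertices of its core. Then $A$ contains the whole copy.*

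*Proof.* Identify $X$ with its copy, and put $Y=X\setminus A$. The number of edges of $X$ that meet $Y$ is $(3|Y|+|\partial Y|)/2$, with the boundary computed in $X$. Therefore
$$0\le\delta(Y/A)\le(\varepsilon-\alpha h/2)|Y|.$$
The coefficient on the right is negative, so $Y$ is empty. Each $t_l$ now lies in $A$ by (C3). ∎

**Lemma 3.3.** *Let $A$ be a finite sparse graph, and let $a_1,\dots,a_k\in A$ be distinct. Form $B$ from the disjoint union of $A$ and $X$ by joining each $a_l$ to the vertices of $I_l$. Then $A\le B$ and $B$ is sparse.*

*Proof.* Let $A'\subseteq A$ and $Y\subseteq X$. If $|Y|<L$, each component of $Y$ is a tree containing at most one vertex of $I$. Hence
$$\delta(Y/A')\ge(1-\alpha)|Y|\ge\eta|Y|.$$
If $|Y|\ge L$, then
$$\delta(Y/A')\ge\varepsilon|Y|-s\ge\eta|Y|+2.$$
In particular $A\le B$. We check the inequality $\delta(A'\cup Y)\ge f(|A'|+|Y|)$ in three cases.

- If $|A'|\ge2$, it holds because the increments of $f$ from $2$ onwards are at most $\eta$.
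- If $|A'|\le1$ and $|Y|<L$, then $A'\cup Y$ is a forest.
- If $|A'|\le1$ and $|Y|\ge L$, then $\delta(A'\cup Y)\ge|A'|+\eta|Y|+2$, and (1) applies. ∎

## 4. The construction

A *pattern* is a tuple $(r,F,o,C,\chi,\bar a)$, where:

- $r\in\mathbb N$;
- $F$ and $C$ are finite graphs, and $o\in F$;
- $\chi$ is a map from the vertices of $C$ to those of $F$;
- $\bar a$ is a nonempty tuple of distinct vertices of $C$.

An isomorphism between patterns with the same $r$ is a pair of graph isomorphisms respecting $o$, $\chi$ and $\bar a$. List the isomorphism types of patterns as $\Pi_0,\Pi_1,\dots$. Let $r_j$ be the first entry of $\Pi_j$, and let $k_j$ be the length of its tuple. Choose $k_j$-markers $W_j$ whose cores $X_j$ have pairwise different sizes. These choices do not depend on $\Gamma$.

A *$\Gamma$-graph* is a graph $A$ with a colouring $c:A\to\Gamma$ under which adjacent vertices have equal or adjacent colours. Write $A^v=c^{-1}(v)$. Embeddings and isomorphisms of $\Gamma$-graphs preserve colours. Let $\Gamma(v,r)$ be the ball of radius $r$ about $v$, which is a finite graph.

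Let $A$ be a sparse $\Gamma$-graph, and let $\bar a$ be a tuple of distinct elements of $A^v$.

- The tuple $\bar a$ *realises* $\Pi_j$ if $c(\operatorname{cl}(\bar a))\subseteq\Gamma(v,r_j)$ and the pattern $(r_j,\Gamma(v,r_j),v,\operatorname{cl}(\bar a),c,\bar a)$ has type $\Pi_j$.
- The tuple $\bar a$ is *$j$-marked* if some injective edge-preserving map $W_j\to A^v$ sends $\bar t$ to $\bar a$.

Realising $\Pi_j$ has the same meaning in $A$ as in any closed subset containing $\bar a$.

Let $\mathcal K_\Gamma$ be the class of finite sparse $\Gamma$-graphs in which, for all $j$, every $j$-marked tuple realises $\Pi_j$. It contains all finite $\Gamma$-graphs that are forests, and all closed subsets of its members.

**Lemma 4.1.**

1. *$\mathcal K_\Gamma$ is closed under free amalgamation over closed subsets.*
2. *If $\bar a$ realises $\Pi_j$ in $A\in\mathcal K_\Gamma$, then $\bar a$ is $j$-marked in some $B\in\mathcal K_\Gamma$ with $A\le B$.*

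*Proof.* (1) By Lemma 2.2 the amalgam is sparse, and both sides are closed in it. Given a copy of a marker, one side contains at least half of its core. By Lemma 3.2 that side contains the whole copy. So the marked tuple realises the required pattern.

(2) Attach $X_j$ to $\bar a$ as in Lemma 3.3, and give the new vertices the colour of $\bar a$. Then $B$ is a sparse $\Gamma$-graph and $A\le B$. Consider a monochromatic copy $\iota:W_i\to B$. If $\iota(X_i)\subseteq A$, the whole copy lies in $A$ by (C3), so $\iota(\bar t)$ realises $\Pi_i$.

Otherwise the connected 3-regular subgraph $U=\iota(X_i)$ meets $X_j$. Each vertex of the attaching set $I\subseteq X_j$ has just one neighbour outside $X_j\setminus I$, so $U$ meets $X_j\setminus I$. The vertices of $X_j\setminus I$ have degree 3 in $B$. So if $U$ contains one of them, it contains all three edges at that vertex.

By Lemma 3.1, $U$ therefore contains every edge meeting $X_j\setminus I$. These are all the edges of $X_j$. Since $U$ is connected and 3-regular, $U=X_j$, and hence $i=j$.

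Finally, $\iota(t_l)$ lies outside $X_j$ and has at least $l+1$ neighbours in $X_j$. So it equals $a_m$ for some $m\ge l$. Injectivity gives $\iota(\bar t)=\bar a$, and this tuple realises $\Pi_j$. ∎

The class $\mathcal K_\Gamma$ has countably many isomorphism types. Fraïssé's construction, using Lemma 4.1(1), gives a union $M=M_\Gamma$ of a chain $A_0\le A_1\le\cdots$ in $\mathcal K_\Gamma$ with the *extension property*:

> If $A\le M$ and $A\le B\in\mathcal K_\Gamma$, then $B$ embeds in $M$ over $A$ with closed image.

By back-and-forth, $M$ is unique up to isomorphism, and every isomorphism between closed subsets extends to an automorphism.

Let $G=G_\Gamma$ be the group of colour-preserving automorphisms, and let $G_X$ be the pointwise stabiliser of $X$. The classes $M^v$ are infinite. By (C2) they are the orbits of $G$.

For closed sets $A,B\supseteq C$, write $A\perp_CB$ if $A\cup B$ is closed and is the free amalgam of $A$ and $B$ over $C$. By Lemma 2.2, this implies $A\perp_CB'$ whenever $C\subseteq B'\le B$. Amalgamation and the extension property give:

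- **(E)** If $A,B,C$ are closed and $C\subseteq A\cap B$, then $gA\perp_CB$ for some $g\in G_C$.

**Lemma 4.2.**

1. *For finite $X$, we have $x\in\operatorname{cl}(X)$ if and only if the $G_X$-orbit of $x$ is finite.*
2. *Distinct vertices $a,x$ are adjacent if and only if $\operatorname{cl}(a,b)=\{a,b,x\}$ for some $b\notin\{a,x\}$.*
3. *If $u$ is adjacent to $c(x)$ in $\Gamma$, then $x$ has neighbours $a,b\in M^u$ with $\operatorname{cl}(a,b)=\{a,b,x\}$.*

*Proof.* (1) The finite set $\operatorname{cl}(X)$ is $G_X$-invariant. If $x\notin\operatorname{cl}(X)$, then (E), with $C=\operatorname{cl}(X)$ and $A=\operatorname{cl}(X\cup\{x\})$, moves $x$ out of any given finite set.

(2) An edge $\{a,x\}$ is closed. By the extension property it extends to a closed path $a,x,b$, and this path is $\operatorname{cl}(a,b)$ by (C3). Conversely, the condition gives $\delta(x/\{a,b\})<0$, so $x$ is adjacent to both $a$ and $b$.

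(3) Extend $\{x\}$ to a closed path $a,x,b$ whose ends have colour $u$. ∎

Let $\widehat G$ be the Polish group of graph automorphisms of $M$ that permute the classes $M^v$. Distinct $u,v\in\Gamma$ are adjacent exactly when an edge joins $M^u$ to $M^v$. So there is a continuous homomorphism $\widehat G\to\operatorname{Aut}(\Gamma)$ with kernel $G$.

Recolouring along an isomorphism $\sigma:\Gamma\to\Delta$ carries $\mathcal K_\Gamma$ onto $\mathcal K_\Delta$, because patterns are taken up to isomorphism. By uniqueness, $\sigma$ lifts to a graph isomorphism $\pi:M_\Gamma\to M_\Delta$ with $c\pi=\sigma c$. Thus $\Gamma\cong\Delta$ implies $G_\Gamma\cong G_\Delta$. Also, by the open mapping theorem,
$$\widehat G/G\cong\operatorname{Aut}(\Gamma).\tag{2}$$
Let $\widehat G^v\le\widehat G$ be the preimage of $\operatorname{Aut}(\Gamma)_v$.

**Lemma 4.3.** *Restriction maps $\widehat G^v$ and $G$ isomorphically onto closed subgroups of $\operatorname{Sym}(M^v)$. For each $n$, the group $G$ has finitely many orbits on $(M^v)^n$.*

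*Proof.* Use Lemma 4.2(3) and induction on the distance from $c(x)$ to $v$. This shows that for every $x\in M$ there is a finite subset of $M^v$ whose pointwise stabiliser in $\widehat G$ fixes $x$. So restriction is a topological embedding. The images are Polish subgroups, hence closed.

The $G$-orbit of $\bar a\in(M^v)^n$ is determined by the isomorphism type of $(\operatorname{cl}(\bar a),\bar a)$. By (C1), this closure has at most $\beta(n)$ vertices, and its colours lie in the finite set $\Gamma(v,\beta(n))$. So only finitely many isomorphism types occur. ∎

Let $N^v$ be the structure on $M^v$ whose relations are all the $G$-invariant ones. By Lemma 4.3 and the Ryll-Nardzewski theorem, it is ℵ₀-categorical with automorphism group $G$.

## 5. Stability

**Proposition 5.1.** *The structure $N^v$ is stable.*

*Proof.* Suppose not. By ℵ₀-categoricity, there are a $G$-invariant relation $R$ and $k$-tuples $\bar a_0,\bar a_1,\dots$ in $M^v$ itself such that $R(\bar a_i,\bar a_j)\iff i<j$. We find an element of $G$ that exchanges two terms of this sequence, which is a contradiction.

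Choose $\gamma\in(0,\alpha)$ smaller than every positive difference between values of $\delta$ on graphs with at most $\beta(2k)$ vertices. Fix a nonprincipal ultrafilter on $\mathbb N$, and call its members *large*.

For closed $C$, the non-negative number $d(C\cup\bar a_i)-\delta(C)$ takes finitely many values as $i$ varies. Let $\lambda(C)$ be its value on a large set. Choose $C$ so that $\lambda(C)$ is close to the infimum:
$$\lambda(C')>\lambda(C)-\gamma\quad\text{for all closed }C'.$$

Put $P_i=\operatorname{cl}(C\cup\bar a_i)$. By (C1), these sets have bounded size and use finitely many colours in total. We can therefore find a large set $J$ and enumerations $\bar p_i$ of $P_i$ such that, for all $i,j\in J$:

- $\delta(P_i)=\delta(C)+\lambda(C)$;
- $\bar p_i\mapsto\bar p_j$ is an isomorphism of $\Gamma$-graphs that fixes $C$ pointwise and sends $\bar a_i$ to $\bar a_j$.

Call a coordinate of these enumerations *constant* if it is constant on a large set. Shrink $J$ so that all such coordinates are constant on $J$. Every other coordinate avoids any given finite subset of $M$ on a large set.

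Fix $i\in J$. Choose $j>i$ in $J$ so that $d(P_i\cup\bar a_j)=\delta(P_i)+\lambda(P_i)$ and no non-constant coordinate of $\bar p_j$ lies in $P_i$. Then $\bar p_i\mapsto\bar p_j$ fixes $P_i\cap P_j$ pointwise.

Let $U=P_i\cup P_j$, and let $m$ be the number of edges between $P_i\setminus P_j$ and $P_j\setminus P_i$. Since $\delta(P_i\cap P_j)\ge\delta(C)$, we have
$$\delta(U)\le\delta(P_i)+\lambda(C)-\alpha m,\qquad d(U)\ge\delta(P_i)+\lambda(P_i).$$
Hence
$$0\le\delta(U)-d(U)<\gamma-\alpha m.$$
So $m=0$, and exchanging $\bar p_i$ with $\bar p_j$ defines an automorphism $\tau$ of the $\Gamma$-graph $U$.

Let $Z=\operatorname{cl}(\bar a_i\cup\bar a_j)$. Minimality of $\delta(Z)$ and submodularity give
$$0\ge\delta(Z)-\delta(Z\cap U)\ge\delta(Z/U)\ge d(U)-\delta(U)>-\gamma.$$
By the choice of $\gamma$, we get $\delta(Z)=\delta(Z\cap U)$, so $Z\subseteq U$. The set $\tau Z$ contains $\bar a_i\cup\bar a_j$ and has the same value of $\delta$ as $Z$. By uniqueness of the minimiser, $\tau Z=Z$. Thus $\tau|_Z$ extends to an element of $G$ that exchanges $\bar a_i$ and $\bar a_j$. ∎

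This proves Theorem D(1).

## 6. Recovering Γ from the group

**Lemma 6.1.** *If $A$ and $B$ are closed and $C=A\cap B$, then $\langle G_A,G_B\rangle=G_C$.*

*Proof.* Let $H=\langle G_A,G_B\rangle\le G_C$.

*Step 1: some $g^*\in H$ satisfies $g^*A\perp_CA$.* Put $D=\operatorname{cl}(A\cup B)$ and $g_0=1$. We define $g_i\in H$ recursively so that, with $D_i=g_iD$, the set $U_i=D_0\cup\dots\cup D_i$ is closed.

Let $F_i=g_iB$ for even $i$, and $F_i=g_iA$ for odd $i$. Then $G_{F_i}\le H$. By (E), choose $k_i\in G_{F_i}$ with $k_iD_i\perp_{F_i}U_i$, and put $g_{i+1}=k_ig_i$.

The sets $F_i$ and $F_{i+1}$ are the images of $A$ and $B$ under $g_{i+1}$, in some order. Hence $F_i\cap F_{i+1}=C$. Since $D_{i+1}\cap U_i=F_i$ for all $i$, it follows that
$$D_{i+2}\cap U_i=F_{i+1}\cap U_i=F_{i+1}\cap F_i=C.$$
So $D_i\cap D_j=C$ whenever $|i-j|\ge2$. Moreover, every edge of $U_n$ lies in some $D_i$. Along a path in $U_n\setminus C$, the least index $i$ with the current vertex in $D_i$ therefore changes by at most one at each step. In particular, such a path from $D_0$ to $D_n$ has at least $n$ vertices.

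Take $n>\max(1,\beta(2|A|))$. Put $g^*=g_n$, $A'=g^*A$ and $Z=\operatorname{cl}(A\cup A')\subseteq U_n$. Since $|Z|<n$, no component of $Z\setminus C$ meets both $A$ and $A'$. So $Z$ is a free amalgam over $C$ of sets $Z_0\supseteq A$ and $Z_1\supseteq A'$. As $A$ and $A'$ are closed,
$$\delta(Z)=\delta(Z_0)+\delta(Z_1)-\delta(C)\ge\delta(A)+\delta(A')-\delta(C)=\delta(A\cup A').$$
Hence $Z=A\cup A'$, and $A'\perp_CA$.

*Step 2: every $k\in G_C$ with $kA\perp_CA$ lies in $H$.* The identity on $A$ and the map $k(g^*)^{-1}$ on $g^*A$ together form an isomorphism of closed sets $A\cup g^*A\to A\cup kA$. Extend it to $u\in G_A$. Then $k\in ug^*G_A\subseteq H$.

*Step 3.* Let $g\in G_C$. By (E), choose $k\in G_C$ with $kA\perp_C\operatorname{cl}(A\cup gA)$. Then $kA\perp_CA$ and $g^{-1}kA\perp_CA$. By Step 2, both $k$ and $g^{-1}k$ lie in $H$, so $g\in H$. ∎

Call an open subgroup *reduced* if it has no proper open subgroup of finite index.

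**Lemma 6.2.** *The reduced open subgroups of $G$ are exactly the groups $G_A$ with $A$ closed. Every open subgroup contains one of these with finite index. The map $x\mapsto G_x$ is a bijection from $M$ onto the set of maximal proper reduced open subgroups.*

*Proof.* Let $H$ be open. Choose a closed set $B$ of least size with $G_B\le H$. For $g\in H$, Lemma 6.1 gives $G_{B\cap gB}\le H$, so $gB=B$. Thus $H$ preserves $B$, and $G_B$ has finite index in $H$. If $H$ is reduced, then $H=G_B$.

Suppose now that $H$ has finite index in $G_A$, with $A$ closed. Then the elements of $B$ have finite $G_A$-orbits, so $B\subseteq A$ by Lemma 4.2(1). Hence $G_A\le G_B\le H$. So $G_A$ is reduced.

For closed $A$ and $B$, Lemma 4.2(1) also shows that $G_A\le G_B$ if and only if $B\subseteq A$. The last assertion follows, because the minimal nonempty closed sets are the singletons. ∎

Since $G=G_\emptyset$, this proves Theorem D(2).

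*Proof of Theorem D(3).* Let $\varphi:G_\Gamma\to G_\Delta$ be an isomorphism. By Lemma 6.2 there is a unique bijection $\pi:M_\Gamma\to M_\Delta$ such that $\varphi$ sends the stabiliser of $x$ to the stabiliser of $\pi x$. From $G_{gx}=gG_xg^{-1}$ we get
$$\varphi(g)=\pi g\pi^{-1}\qquad(g\in G_\Gamma).$$
So $\pi$ sends orbits to orbits, that is, colour classes to colour classes. It preserves closures by Lemma 4.2(1), and is therefore a graph isomorphism by Lemma 4.2(2). Hence it induces an isomorphism $\Gamma\to\Delta$. The converse implication was proved in Section 4.

Taking $\Delta=\Gamma$ shows that conjugation is a surjective homomorphism $\widehat G\to\operatorname{Aut}(G)$. It is injective, since an element that centralises $G$ normalises every $G_x$, and so fixes every $x$. It is continuous: if $G_A\le H\le G$ and $g\in G$, then conjugation by any element fixing $A\cup gA$ pointwise preserves the coset $gH$. Both groups are Polish, so this map is a topological isomorphism. It sends $G$ onto $\operatorname{Inn}(G)$, and (2) gives $\operatorname{Out}(G)\cong\operatorname{Aut}(\Gamma)$. ∎

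## 7. The graph on one colour class

*Proof of Theorem D(4).* The graph on $M^v$ is a reduct of $N^v$, so it is stable and ℵ₀-categorical. By (2) and Lemma 4.3, it remains to show that each automorphism $g$ of this graph is the restriction of an element of $\widehat G^v$. These restrictions form a closed group. So it suffices to match $g$ on a given nonempty $n$-tuple $\bar a$ of distinct elements.

A tuple in $M^v$ is $j$-marked if and only if it realises $\Pi_j$. One direction is the definition of $\mathcal K_\Gamma$. The other follows from Lemma 4.1(2) and the extension property. Being $j$-marked depends only on the graph $M^v$. Hence $\bar a$ and $g\bar a$ realise the same patterns.

By (C1), for every $r\ge\beta(n)$ the tuple $\bar a$ realises a pattern with first entry $r$. So there are an automorphism $\sigma_r$ of $\Gamma(v,r)$ fixing $v$, and a graph isomorphism $\theta_r:\operatorname{cl}(\bar a)\to\operatorname{cl}(g\bar a)$, such that
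$$\theta_r\bar a=g\bar a,\qquad c\theta_r=\sigma_rc.$$
There are finitely many possibilities for $\theta_r$, and each $\sigma_r$ preserves the smaller balls about $v$. Since balls are finite, a diagonal subsequence gives $\sigma\in\operatorname{Aut}(\Gamma)_v$ and a graph isomorphism $\theta:\operatorname{cl}(\bar a)\to\operatorname{cl}(g\bar a)$ with $\theta\bar a=g\bar a$ and $c\theta=\sigma c$.

Lift $\sigma$ to $\pi\in\widehat G^v$. Then $\theta\pi^{-1}$ is a colour-preserving isomorphism between closed sets, so it extends to some $k\in G$. The element $k\pi\in\widehat G^v$ sends $\bar a$ to $g\bar a$. ∎

## 8. Proofs of Theorems A, B and C

### Coding by locally finite graphs

Let $S=(V,(R_n)_{n\ge1})$ be a nonempty countable structure with binary relations, where $R_1$ is equality. Assume that the union of the relations is connected as an undirected graph. Assume also that each element occurs in only finitely many triples $(n,x,y)$ with $R_n(x,y)$.

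Define a graph $\Gamma(S)\supseteq V$ as follows. Attach a pendant path of length 1 to each $x\in V$. For each triple $(n,x,y)$ as above, add new vertices $p,q$ and edges $xp$, $pq$, $qy$. Attach pendant paths of lengths $2n$ and $2n+1$ to $p$ and $q$ respectively.

This graph is connected and locally finite. Its vertices of degree at least 3 are exactly the elements of $V$ and the vertices $p,q$. The lengths of the pendant paths determine their roles. So restriction to $V$ is a bijection from the isomorphisms $\Gamma(S)\to\Gamma(S')$ to the isomorphisms $S\to S'$. It gives an isomorphism of topological groups $\operatorname{Aut}\Gamma(S)\cong\operatorname{Aut}S$.

### Proof of Theorem A

The upper bound is the theorem of [NST] that isomorphism of oligomorphic groups is Borel reducible to a Borel equivalence relation with countable classes.

For the lower bound, let $a,b$ freely generate $F_2$. Given $x\subseteq F_2$, let $S_x$ have domain $F_2$, with equality and the relations
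$$R_2=\{(g,ga):g\in F_2\},\quad R_3=\{(g,gb):g\in F_2\},\quad R_4=\{(g,g):g\in x\}.$$
The remaining relations are empty. The isomorphisms $S_x\to S_y$ are exactly the left translations that carry $x$ to $y$.

Put $\Gamma_x=\Gamma(S_x)$, and let $v$ be the identity of $F_2$. Then $\operatorname{Aut}(\Gamma_x)_v$ is trivial. Let $N_x$ be the graph induced on the class $M^v$ of $M_{\Gamma_x}$. By Theorem D, it is stable and ℵ₀-categorical, and $\operatorname{Aut}(N_x)\cong G_{\Gamma_x}$ is G-finite. Moreover
$$x\,E_\infty\,y\iff\Gamma_x\cong\Gamma_y\iff\operatorname{Aut}(N_x)\cong\operatorname{Aut}(N_y).$$

It remains to check that the assignment is Borel. All the graphs $\Gamma_x$ have their vertices in one countable set of colours. Whether a given finite coloured graph belongs to $\mathcal K_{\Gamma_x}$ is a Borel condition on $x$, since it depends only on finitely many balls of $\Gamma_x$.

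Fix a list of all pairs $A\le B$ of finite coloured graphs on subsets of $\mathbb N$, in which each pair occurs infinitely often. Start with $A_0=\emptyset$. At stage $n$ consider the $n$th pair. If $A\le A_n$ and $B\in\mathcal K_{\Gamma_x}$, freely amalgamate a copy of $B$ with $A_n$ over $A$, using the least unused numbers as new vertices. Otherwise put $A_{n+1}=A_n$.

This produces $M_{\Gamma_x}$ as a Borel function of $x$. Enumerating $M^v$ in increasing order gives a Borel copy of $N_x$ on $\mathbb N$. Finally, $N\mapsto\operatorname{Aut}(N)$ is Borel on ℵ₀-categorical structures, because a finite partial map extends to an automorphism exactly when it is elementary. ∎

### Realising t.d.l.c. groups

**Lemma 8.1.** *Every t.d.l.c. Polish group $H$ is isomorphic to $\operatorname{Aut}(\Gamma)$ for some $\Gamma$. If $H$ is countable, one can arrange that some vertex has trivial stabiliser. If $H$ is compact, one can arrange instead that some vertex is fixed.*

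*Proof.* By van Dantzig's theorem, choose compact open subgroups $U_0\ge U_1\ge\cdots$ that form a basis at the identity. For the second assertion take every $U_n$ trivial. For the third take $U_0=H$.

Let $(d_n)$ list a countable dense subset of $H$, with each element repeated infinitely often. Let $S$ have domain $\bigsqcup_nH/U_n$, with equality and the relations
$$Q_n=\{(gU_{n+1},gU_n):g\in H\},\qquad T_n=\{(gU_n,gd_nU_n):g\in H\}.$$
Each element occurs in finitely many related pairs, because the sets $U_n$ and $U_nd_n^{\pm1}U_n$ are compact. The $Q_n$ connect every element to level 0. Each coset $gU_0$ contains some $d_n$, so it is connected to $U_0$ through $d_nU_n$ and $U_n$. Thus $\Gamma(S)$ is defined.

Left translation embeds $H$ topologically in $\operatorname{Aut}(S)$. Conversely, let $\theta\in\operatorname{Aut}(S)$. It preserves the $Q_n$, so it induces a continuous permutation of $H=\varprojlim H/U_n$ with $\theta(gU_n)=\theta(g)U_n$. After composing with a translation, we may assume $\theta(1)=1$. Preservation of $T_n$ then gives $\theta(d_n)\in U_nd_nU_n$. Each element of the dense set is listed infinitely often, so $\theta$ fixes all of them. Hence $\theta$ is the identity. So $H\cong\operatorname{Aut}\Gamma(S)$, and the vertex $U_0$ has stabiliser $U_0$. ∎

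### Proof of Theorem B

By Lemma 8.1 and Theorem D(1) and (3), every t.d.l.c. Polish group occurs for a stable structure. By the theorem of [NP] quoted in the introduction, no other group occurs. This proves (1).

If $H$ is countable, choose $\Gamma$ and $v$ with $\operatorname{Aut}(\Gamma)\cong H$ and $\operatorname{Aut}(\Gamma)_v=1$. By Theorem D(4), $G_\Gamma$ is the full automorphism group of the stable ℵ₀-categorical graph $M^v$. Its outer automorphism group is $H$.

For completeness we recall why the converse in (2) holds. Let $N$ be ℵ₀-categorical in a finite relational language, let $G=\operatorname{Aut}(N)$, and let $\varphi\in\operatorname{Aut}(G)$. The action of $G$ on $N$ twisted by $\varphi$ is continuous and has finitely many orbits. So it is isomorphic to the action on a $\emptyset$-definable set of imaginaries, and the basic relations of $N$ become $\emptyset$-definable relations on that set. There are countably many possibilities for these data. Two automorphisms of $G$ with the same data differ by conjugation by an automorphism of $N$. Hence $\operatorname{Out}(G)$ is countable. ∎

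### Proof of Theorem C

Let $Q$ be a metrizable profinite group. By Lemma 8.1, choose $\Gamma$ and $v$ with $\operatorname{Aut}(\Gamma)_v\cong Q$. Let $N$ be the graph $M^v$, and put $\Lambda=\operatorname{Aut}(N)$. By Theorem D(2) and (4), $\Lambda^\circ=G_\Gamma$ and $\Lambda/\Lambda^\circ\cong Q$. For $Q=(\mathbb Z/2)^{\mathbb N}$, a non-open subgroup of index 2 in $Q$ pulls back to one in $\Lambda$. So the small index property fails.

For the last assertion we follow Evans and Hewitt ([EH]; see also [BEKP]). They construct a metrizable profinite group $K$ with a finite central subgroup $F$ such that $F$ has an abstract complement, but $K$ is not topologically isomorphic to $K/F\times F$. Take $N$ and $\Lambda$ as above for $Q=K/F$, with quotient map $q:\Lambda\to K/F$. Put
$$\Lambda_1=\Lambda\times F,\qquad\Lambda_2=\{(g,k)\in\Lambda\times K:q(g)=kF\}.$$
If $r:K\to F$ is an abstract retraction, then $(g,k)\mapsto(g,r(k))$ is an abstract isomorphism $\Lambda_2\to\Lambda_1$. On the other hand, $\Lambda_1^\circ$ and $\Lambda_2^\circ$ both equal $G_\Gamma\times1$. The respective quotients are $K/F\times F$ and $K$. So $\Lambda_1$ and $\Lambda_2$ are not topologically isomorphic.

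Choose an open normal subgroup $U\le K$ with $U\cap F=1$. The map $(g,k)\mapsto(g,kU)$ identifies $\Lambda_2$ with an open subgroup of $\Lambda\times K/U$. Thus each $\Lambda_i$ is open in the automorphism group of the disjoint union of $N$ and a finite structure. It therefore contains the stabiliser of some tuple $\bar a$. It is then the automorphism group of the expansion by the single $\bar a$-definable relation $\Lambda_i\bar a$. These two expansions are stable, ℵ₀-categorical and in finite languages. By [AZ] they are not bi-interpretable. ∎

We do not know whether Theorems A and B(2) remain true for structures that are homogeneous in a finite relational language, with the stability requirement dropped.
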